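\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}

\title{Constant mean curvature hypersurfaces \\ in a prescribed homology class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
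\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill $\Box$ \medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:} }

\begin{document}

\maketitle

\section{Introduction}

Throughout this paper $(M^{m+1},g)$ is a closed, connected, oriented Riemannian manifold. If $S$ is a closed oriented hypersurface immersed in $M$, with unit normal $\nu$, we write $A=\nabla\nu$ for its shape operator and
\[
H:=\tr A
\]
for its mean curvature. (The unit sphere has $H=m$, which is $m$ times the value in the convention of \cite{MMP}.) Such a hypersurface carries a class $[S]\in H_m(M;\Z)$. Our purpose is to determine which classes occur when $H$ is constant.

\medskip

For $H\neq0$, the general existence theorems produce homologically trivial hypersurfaces. This is the case for the small spheres of Ye \cite{Ye} and Pacard and Xu \cite{PX}, for the min-max hypersurfaces of Zhou and Zhu \cite{ZZ} and Bellettini and Wickramasekera \cite{BW}, and for the tubes which Mahmoudi, Mazzeo and Pacard \cite{MMP} construct about nondegenerate minimal submanifolds. One can reach a nontrivial class by perturbing a nondegenerate minimal hypersurface, but only when $H$ is small. The paper \cite{MMP}, in which hypersurfaces may be embedded or immersed, proposes that this reflects a general law.

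\smallskip

\noindent{\bf Conjecture \cite{MMP}:} {\sl In a given closed manifold, a sequence of constant mean curvature hypersurfaces whose mean curvatures tend to infinity is homologically trivial from some point on.}

\smallskip

There is one classical obstruction, of the kind used in \cite{KKS}. A Killing field $X$ is divergence free, so the number
\[
\Flux_\fa(X):=\int_S\la X,\nu\ra
\]
depends only on $\fa=[S]$. If $S$ has constant mean curvature $H_0$, then $H_0\Flux_\fa(X)=0$ by the first variation formula. We prove that there is no other obstruction.

\begin{theorem}\label{th:main}
Let $m\geq3$, $\fa\in H_m(M;\Z)$ and $H_0\in\R$. The class $\fa$ contains a smooth, closed, connected, immersed hypersurface of constant mean curvature $H_0$ if and only if
\begin{equation}\label{eq:flux}
H_0\,\Flux_\fa(X)=0\qquad\mbox{for every Killing field $X$ of $M$.}
\end{equation}
In that case it contains infinitely many, with distinct images.
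\end{theorem}

No curvature, nondegeneracy or genericity assumption is made, and no value of $H_0$ is excluded. For $m\geq3$, the conjecture therefore holds for immersed hypersurfaces of $M$ exactly when every nonzero class has nonzero flux against some Killing field. It holds in flat tori, for instance. It fails whenever $b_1(M)>0$ and the isometry group is finite, and then \emph{every} class is realized with \emph{every} mean curvature.

The case $H_0=0$ shows that every class contains a smooth immersed minimal hypersurface. In ambient dimension eight or more, area minimizers may be singular. To our knowledge, smooth representatives were known there only for generic metrics and up to dimension eleven, see \cite{CMSW} and its references. For the corresponding min-max problem see \cite{LW}, \cite{CGSST}.

\medskip

The conjecture becomes true under either of two additional hypotheses, and for elementary reasons.

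\begin{proposition}\label{pr:emb}
Let $m\geq1$ and let $S$ be closed, with constant mean curvature $H_0$. Then $[S]=0$ in each of the following cases:

(i) $S$ is embedded, $\Ric\geq-mk^2$ for some $k\geq0$, and $|H_0|>mk$;

(ii) $S$ has area less than $c\,|H_0|$, where $c>0$ depends only on $(M,g)$.
\end{proposition}

Part (i) is a variant of an argument of Frankel \cite{Fra}. For surfaces in three-manifolds, separation at large mean curvature is due to Rosenberg \cite{Ros}.

\medskip

Every class is represented by some smooth hypersurface, so the existence part of Theorem~\ref{th:main} follows from a more precise statement.

\begin{theorem}\label{th:h}
Let $m\geq3$, and let $S_0$ be any closed oriented immersed hypersurface whose class satisfies (\ref{eq:flux}). For each $\e>0$ there is a smooth, closed, connected, immersed hypersurface $S$ of constant mean curvature $H_0$ such that:

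(i) $[S]=[S_0]$, and $S$ is diffeomorphic to the connected sum of the components of $S_0$ and of copies of $S^1\times S^{m-1}$;

(ii) $S$ contains a normal graph, of $\calC^1$ norm less than $\e$, over the complement in $S_0$ of finitely many disjoint discs of total area less than $\e$;

(iii) $\max_S|A|>1/\e$.
\end{theorem}

We need $m\geq3$ because the catenoid in $\R^{m+1}$ then lies in a slab. Our proof does not cover surfaces in three-manifolds.

\medskip

Here is the idea. We build a homologically trivial hypersurface $\Sigma$ which passes very close to every point of $M$ in every direction, and we suspend $S_0$ from it by small catenoidal necks. Each neck exerts a point force, and together these forces make up the difference between $H(S_0)$ and $H_0$. The hypersurface $\Sigma$ is assembled from many copies of one piece of Euclidean minimal hypersurface, scaled to size $r$, and its mean curvature can be made constant up to any power of $r$.

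The difficulty is that the number of pieces grows faster than the error decays. The Jacobi operator of $\Sigma$ may thus have eigenvalues which are much smaller than the error. We remove them with further necks, placed at random among the points where $\Sigma$ is almost tangent to itself. These add a nonnegative term to the Jacobi operator. The number of small eigenvalues is then bounded by a fixed power of $1/r$, however many pieces there are, and only Killing fields can prevent these eigenvalues from moving as the density of necks varies.

\medskip

Several ingredients have known sources. The combination of an approximate solution of high order with a spectral gap obtained by varying a parameter comes from \cite{MM} and \cite{MMP}. Joining almost tangent sheets by catenoids is the basis of the constructions of Kapouleas, see \cite{Kap}, \cite{KMc}, and \cite{CS} for a recent doubling theorem without symmetry. The analysis on the higher dimensional catenoid is as in \cite{FP}. Closing up equidistributed pieces by a matching argument is inspired by Kahn and Markovic \cite{KM}, and we use it in the form given by Lax \cite{Lax}. That many small holes produce a term of order zero was observed by Cioranescu and Murat \cite{CM}.

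\medskip

The obstructions are dealt with in \S2. We study a single neck in \S3 and construct the basic piece in \S4. In \S5 we improve the approximate solution to arbitrary order, and in \S6 we estimate the spectrum of the linearized operator. Theorem~\ref{th:h} is proved in \S7.

\medskip

\noindent{\bf Notation:} We set $n=m+1$. The linearized mean curvature operator is $L=-\Delta-|A|^2-\Ric(\nu,\nu)$, and $H(u)$ is the mean curvature of the normal graph of $u$. The unit tangent bundle is $SM$. For $s\in\R$, $\iota_s$ is the involution of $SM$ which follows the geodesic flow for time $-s$ and then reverses the vector. It preserves volume.

\section{The obstructions}

For any vector field $X$ on $M$,
\begin{equation}\label{eq:fv}
\int_S\dv_SX=\int_SH\,\la X,\nu\ra .
\end{equation}
The left side vanishes when $X$ is Killing, which proves that (\ref{eq:flux}) is necessary.

\medskip

\noindent{\bf Proof of Proposition~\ref{pr:emb}:} For (ii), apply (\ref{eq:fv}) to the fields dual to a basis of harmonic $1$-forms. This bounds the pairings of $[S]$ with a basis of $H^m(M;\R)$ by $C\,|S|/|H_0|$. Since $H_m(M;\Z)$ is a lattice in $H_m(M;\R)$, the class vanishes if this ratio is small.

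For (i), we may assume $H_0>0$. Cut $M$ along $S$. Suppose that some component has a part of its boundary where $\nu$ points outward and another where $\nu$ points inward. A shortest path from the first part to the second is a geodesic of some length $l>0$, orthogonal to $S$ at both ends. Sum the second variation formula over $m$ parallel normal fields multiplied by $\varphi(t)=e^{-H_0t/m}$. This gives
\[
0\leq\int_0^l(m\varphi'^2+mk^2\varphi^2)-H_0+H_0\,\varphi(l)^2=\Big(mk^2-\frac{H_0^2}{m}\Big)\int_0^l\varphi^2<0,
\]
a contradiction. So $S$ is the oriented boundary of the union of those components out of which $\nu$ points. \epf

From now on $m\geq3$.

\section{Catenoidal necks}

\subsection{Joining two sheets}

Let $\calC\subset\R^m\times\R$ be the catenoid with waist radius $1$. Its ends are the graphs $z=\pm(h+\mathsf c(x))$, where $h>0$ and
\[
\mathsf c(x)=-\tfrac1{m-2}|x|^{2-m}+\calO(|x|^{4-3m}).
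\]
The force exerted by a neck across a signed gap $s$ will be
\[
f(s):=|S^{m-1}|\,\operatorname{sign}(s)\,(|s|/2h)^{m-1}.
\]
Note that $f$ is odd and increasing.

Fix $\alpha\in(0,1)$, an ambient manifold of bounded geometry, and $|H_0|\leq1$. A \emph{centered pair} consists of normal coordinates $(x,z)$ and two oriented graphs
\[
S^\pm:\quad z=\pm\big(ht+\theta\cdot x+v^\pm(x)\big),\qquad|x|\leq2d_\pm,
\]
where $t>0$, $\theta\in\R^m$, $v^\pm(0)=0$, $Dv^\pm(0)=0$, and $|D^2v^\pm|+d_\pm^\alpha[D^2v^\pm]_\alpha\leq\Lambda$ for some $\Lambda\geq1$. One normal points up and the other down. The \emph{gap} is $s=2ht$ if the normal of $S^+$ points up, and $s=-2ht$ otherwise. The graphs may cross. We set
\[
d=\max d_\pm,\qquad\eta=\Lambda\,d^{\frac1m}t^{1-\frac1m},\qquad\e_\pm=\Lambda\,d^{\frac1m}d_\pm^{1-\frac1m}+(t/d_\pm)^{2m-2}.
\]
Let $\chi$ be a cutoff equal to $0$ for $|x|\leq2t$ and to $1$ for $|x|\geq3t$.

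\begin{lemma}\label{le:neck}
There are constants $C_0,c_0>0$ and a fixed smooth function $\zeta$, supported in the unit ball and of integral $1$, with the following property. If $\Lambda d\leq c_0$, $t\leq c_0d_\pm$ and $|\theta|\leq2C_0\eta$, then there are a vector $\vartheta$ with $|\vartheta|\leq C_0\eta$, a function $\calF$ on $S^+\sqcup S^-$ supported where $|x|\leq d_\pm$, and an oriented hypersurface $\tilde S$ obtained by replacing these two discs by an annulus, such that:

(i) if $\vartheta=\theta$, then at points with the same $x$
\[
H(\tilde S)-H_0=\chi\,\big(H(S^\pm)+\calF-H_0\big);
\]

(ii) $\calF=f(s)\,d_\pm^{-m}\big(\zeta(x/d_\pm)+\calO(\e_\pm)\big)$, in the $\calC^{0,\alpha}$ norm at scale $d_\pm$;

(iii) $t^{-1}\tilde S$ is $\calO(\eta)$-close to $\calC$ in $\calC^2$ on compact sets, and for $|x|\geq3t$ the heights of $\tilde S$ and $S^\pm$ differ by $\calO(t)$ and their slopes by $\calO(t/|x|)$.

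\noindent The construction commutes with isometries. On sets bounded in $\calC^{2,\alpha}$, it is continuous for the $\calC^2$ topology.
\end{lemma}

\pf Reversing the orientation changes the signs of $s$, $H$, $H_0$ and $\calF$, so we assume $s>0$.

\step{1} Let ${\bf n}$ be a transverse field on $\calC$ which has the symmetries of $\calC$ and equals $\pm\del_z$ on the ends for $|x|\geq2$. Let $\calL$ be the linearized mean curvature operator for displacements along ${\bf n}$. Put $\mu=3-m-\frac1m\in(2-m,0)$, and let $\calC^{j,\alpha}_\mu$ be the usual weighted H\"older space of functions which are $\calO(|x|^\mu)$. The Jacobi operator $\calC^{2,\alpha}_\mu\to\calC^{0,\alpha}_{\mu-2}$ is a compact perturbation of the Laplacian. Hence it has index zero, and its kernel and cokernel consist of the decaying Jacobi fields.

We find these by separating variables. The rotationally invariant Jacobi fields come from vertical translation and dilation. They have nonzero limits at the ends, and one is odd while the other is even, so no combination decays. In the first spherical harmonics we have the horizontal translations $\nu_i\sim-x_i|x|^{-m}$ and the rotations, which grow. The radial profile of $\nu_i$ does not vanish, so Sturm comparison excludes the higher harmonics. Thus the kernel and cokernel are spanned by the $\nu_i$.

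By Green's formula, $\int\nu_i\,\calL(\chi x_j)=2|S^{m-1}|\delta_{ij}$. Therefore
\[
(w,\vartheta)\longmapsto\calL(w+\chi\,\vartheta\cdot x)
\]
maps $\calC^{2,\alpha}_\mu\times\R^m$ onto $\calC^{0,\alpha}_{\mu-2}$. We fix a right inverse which commutes with the symmetries.

\step{2} Displace $t\calC$ along ${\bf n}$ by $\chi(\theta\cdot x+v^\pm)+w$. We ask that the result have mean curvature $H_0+\chi(H(S^\pm)-H_0)$, and write this equation as
\[
\calL(w+\chi\,\theta\cdot x)=E(w).
\]
We measure $w$ and $E$ in the above norms after rescaling by $1/t$. For $|x|\geq3t$, let $U=ht+\theta\cdot x+v^\pm$ and $\phi=t\,\mathsf c(x/t)+w$, and let $\calM$ be the mean curvature operator for graphs. Then
\[
E=\calL(w+\theta\cdot x)-\big(\calM(U+\phi)-\calM(U)\big).
\]
If the metric is Euclidean and $v^\pm=0$, then $E$ vanishes to second order at $(\theta,w)=0$, and each of its terms contains a factor $D^2\mathsf c$ or $D^2w$. Restoring $v^\pm$ and the metric changes the coefficients of the operator $\phi\mapsto\calM(U+\phi)-\calM(U)$ by $\calO(\Lambda|x|)$, in the scale invariant sense. Acting on $t\,\mathsf c(x/t)$, this contributes at most $C\Lambda|x|\,(t/|x|)^{1-1/m}\leq C\eta$ to the weighted norm. In the region $|x|\leq3t$ the corresponding contribution is $\calO(\Lambda t)$. So, on $|x|\leq2d_\pm$,
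\begin{equation}\label{eq:E}
\|E(w)\|\leq C\big(\eta+(|\theta|+\|w\|)^2+\Lambda d\,\|w\|\big),
\end{equation}
and $E$ has Lipschitz constant $C(|\theta|+\|w\|+\Lambda d)$.

Cut off $E$ between $|x|=d_\pm$ and $|x|=2d_\pm$. The contraction principle then solves $\calL(w+\chi\,\vartheta\cdot x)=E(w)$ with $\|w\|+|\vartheta|\leq C_0\eta$. If $\vartheta=\theta$, the required equation holds for $|x|\leq d_\pm$.

\step{3} Let $\psi(x/d_\pm)$ be a radial cutoff equal to $1$ for $|x|\leq d_\pm/2$ and to $0$ for $|x|\geq d_\pm$. We define $\tilde S$ by replacing $\phi$ with $\psi\phi$. We set $\calF=0$ for $|x|\leq d_\pm/2$, and elsewhere
\[
\calF=\calM(U+\psi\phi)-\calM(U)-\psi\,\big(\calM(U+\phi)-\calM(U)\big).
\]
Then (i) and (iii) hold. Where $|x|\sim d_\pm$ we have $\phi=-\frac{t^{m-1}}{m-2}|x|^{2-m}(1+\calO(\e_\pm))$, and $\calF$ equals $-[\Delta,\psi]\phi$ up to a relative error $\calO(\e_\pm)$. The leading term has integral $|S^{m-1}|t^{m-1}$, which gives (ii). Continuity follows from the uniqueness of the fixed point and compactness. \epf

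The same estimates hold in each $\calC^{j,\alpha}$ if the data are more regular. The construction then depends smoothly on parameters. The derivatives of $E$ with respect to $\theta$, $\log t$ and $v^\pm$ (the last measured in the norm defining $\Lambda$) are $\calO(\eta)$, by the argument which gave (\ref{eq:E}). Hence so are those of $(w,\vartheta)$, and (ii) may be differentiated in these variables.

\subsection{Locating the neck}

Let $S$ and $S'$ be oriented hypersurfaces of bounded geometry. Suppose that $(p',\nu')$ is within distance $\beta$ of $\iota_{s_0}(p,\nu)$, with $\beta$ and $s_0$ small, and that
\begin{equation}\label{eq:nd}
|\det(A(p)+A(p'))|\geq c>0.
\end{equation}
Here $A(p')$ is carried to $T_pS$ by parallel transport and projection. Let $u,u'$ be small in $\calC^2$ and bounded in $\calC^{2,\alpha}$.

\begin{lemma}\label{le:center}
For each small $\theta$, the normal graphs of $u$ and $u'$ form a centered pair with this $\theta$, for a unique origin and vertical axis near $p$ and $\pm\nu$. Let $\varsigma=|\theta|+\beta+\sup(|\nabla u|+|\nabla u'|)$. The axis meets the graphs at points lying over the $C\varsigma$-neighborhoods of $p$ and $p'$, and the gap is
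\[
s=s_0+u(p)+u'(p')+\calO(\beta+\varsigma^2),
\]
provided this quantity is nonzero.
\end{lemma}

\pf The origin, the axis and $s$ are $2m+2$ unknowns, and we prescribe two heights and two slopes. Up to sign, $A+A'$ is the Hessian of the difference of the heights. So the linearized system is invertible by (\ref{eq:nd}), and the inverse function theorem applies. The formula for $s$ is exact when $\varsigma=0$. The difference of the heights has gradient $\calO(\varsigma)$ in the region concerned, which gives the error term. \epf

We identify horizontal vectors with $T_pS$ by parallel transport and the minimal rotation. In all applications $t$ stays close to a nominal value, and $\theta\mapsto\vartheta$ maps a fixed ball of radius comparable to $\eta$ into itself. We can thus include the equation $\vartheta=\theta$ in a Schauder fixed point argument.

\begin{lemma}\label{le:der}
Suppose that the metric is Euclidean, $H_0=\beta=0$, $d_\pm=d$, and that $u,u'$ are $\calO(t^{m-1})$ with their derivatives. Fix $d$ small. For $t$ small, the equation $\vartheta=\theta$ has a unique solution, which persists and varies smoothly with the hypersurfaces, the metric and $H_0$. If the hypersurfaces move with normal velocities $\dot u,\dot u'$, then in $\calC^{j-2,\alpha}$
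\[
\dot\calF=f'(s)\Big(\big(\dot u(p)+\dot u'(p')\big)\,\zeta_*+o(1)\,\|(\dot u,\dot u')\|_{\calC^{j,\alpha}}\Big)\qquad\mbox{as }t\to0.
\]
Here $\zeta_*=d^{-m}(\zeta(x/d)+\calO(d))$ does not depend on the velocities.
\end{lemma}

\pf Let $\mathsf n$ be the norm of the velocities, and let $\theta$ vary too. The origin, the axis and $v^\pm$ have derivatives $\calO(\mathsf n+|\dot\theta|)$, with constants depending on $d$. The difference of the heights has gradient $2\theta=\calO(\eta)$ at the center, so
\[
\dot s=\dot u(p)+\dot u'(p')+\calO(\eta)(\mathsf n+|\dot\theta|),\qquad
\dot\vartheta=\calO(\eta)\big(\mathsf n+|\dot\theta|+|\dot s|/t\big).
\]
Since $\eta^2/t\to0$, the map $\theta\mapsto\vartheta$ is a contraction. Along its fixed point, $t|\dot\theta|=o(1)\mathsf n$ and $\dot s=\dot u(p)+\dot u'(p')+o(1)\mathsf n$. Finally, differentiating Lemma~\ref{le:neck}(ii) gives $\dot\calF=f'(s)\,\dot s\,\zeta_*+\calO(t^{m-1})(\mathsf n+|\dot\theta|)$. \epf

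\section{The building block}

A connected open subset $U$ of a minimal hypersurface in $\R^n$ will be called \emph{rich} if the matrices of its shape operator, at all points of $U$ and in all oriented orthonormal bases, have two properties:

\smallskip

(R1) they satisfy no nontrivial relation $c_0+\la c_1,A\ra+\la c_2,A^2\ra=0$, where $c_0\in\R$, $c_1$ is symmetric and trace free, and $c_2$ is symmetric;

(R2) for each symmetric matrix $A_1$, one of them makes $A_1+A$ invertible.

\smallskip

\noindent By analyticity, (R2) then holds for almost every point and basis.

\begin{lemma}\label{le:rich}
A minimal hypersurface which is sufficiently $\calC^2$-close to the part $4<|x|<5$ of one end of $\calC$ is rich.
\end{lemma}

\pf On $\calC$ we have $A=a(I-m\,e\otimes e)$ and $A^2=a^2(I+m(m-2)\,e\otimes e)$, where $e$ is an arbitrary unit vector and $a$ ranges over an interval. Separating powers of $a$ in a relation gives $c_0=0$, $c_1(e,e)=0$ and $\tr c_2+m(m-2)c_2(e,e)=0$. Hence all $c_i$ vanish. Linear independence is an open condition, so (R1) follows.

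For (R2), take $e$ to be an eigenvector of $A_1$. Then $A_1+A$ is singular for at most $m$ values of $a$. We can choose $a$ at a definite distance from these, so that the inverse is bounded independently of $A_1$. This also survives perturbation. \epf

\begin{proposition}\label{pr:block}
There is a compact minimal hypersurface $B_0$ immersed in $\R^n$, diffeomorphic to a sphere with finitely many discs removed and containing a rich region, such that each boundary component lies in a hyperplane and $B_0$ continues smoothly by reflection in that hyperplane.
\end{proposition}

\pf We pull the unit sphere outward by many necks. Let $\{p_i\}$ be a maximal $\ell$-separated subset of $S^m$, with Voronoi cells $V_i$, and define $s_i<0$ by $f(s_i)=-m|V_i|$. Take $\alpha=1/20$, and consider the radial graphs $e^{u(p)}p$ with
\begin{equation}\label{eq:ball0}
\|u\|_{\calC^1}\leq\ell^{1/3},\qquad\|u\|_{\calC^{2,\alpha}}\leq\ell^{-2\alpha}.
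\end{equation}
Given $\theta_i$, there is a unique hyperplane such that the graph and its mirror image form a centered pair with gap $s_i$ and slope $\theta_i$, whose axis passes through $e^{u(p_i)}p_i$. Apply Lemma~\ref{le:neck} with $H_0=0$, $d_\pm=\ell/10$ and $\Lambda=C\ell^{-2\alpha}$. Since $t\sim\ell^{m/(m-1)}$, we have $\e_\pm\leq\ell^{1/2}$.

Put $W=(1+|\nabla u|^2)^{1/2}$, so that $e^{mu}W$ is the area element, and let $f_i=e^{mu}W\calF_i$. The equation $H+\sum\calF_i=0$ reads
\[
e^{(m-1)u}\big(m-W\dv(\nabla u/W)\big)+\sum f_i=0.
\]
We rewrite it as
\begin{equation}\label{eq:block}
\big(m(m-1)-\Delta\big)u=-\Big(m+\sum f_i\Big)+Q(u),
\end{equation}
where $Q(u)=(e^{(m-1)u}-1)\Delta u-e^{(m-1)u}W^{-2}\nabla^2u(\nabla u,\nabla u)+\calO(u^2)$.

The function $m+\sum f_i$ is bounded, and its mean on each $V_i$ is $\calO(\ell^{1/2})$. So it is $\calO(\ell^{1/2})$ in every $W^{-1,\fp}$, and it is $\calO(\ell^{-\alpha})$ in $\calC^{0,\alpha}$. Integrating the first term of $Q(u)$ by parts shows that $Q(u)$ is $\calO(\ell^{2/3-2\alpha})$ in $W^{-1,\fp}$. It is $o(\ell^{-2\alpha})$ in $\calC^{0,\alpha}$. Inverting the left side of (\ref{eq:block}) thus yields a function which is $\calO(\ell^{1/2})$ in $W^{1,\fp}$ and $o(\ell^{-2\alpha})$ in $\calC^{2,\alpha}$. By interpolation with $\fp$ large, it satisfies (\ref{eq:ball0}) when $\ell$ is small.

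Schauder's theorem now solves (\ref{eq:block}) together with the equations $\vartheta_i=\theta_i$. Each neck is minimal and symmetric about its hyperplane, and we keep half of it. Lemma~\ref{le:rich} provides a rich region. \epf

\section{Improvement of the approximate solution}

\subsection{Templates}

A \emph{template} is a compact oriented minimal hypersurface $B$ immersed in $\R^n$, whose components are spheres with discs removed, together with the following data. The boundary components are grouped in pairs $(\del_e,\del_e')$. For each pair there is an orientation preserving motion $\gamma_e(y)=O_ey+b_e$ which takes $\del'_e$ to $\del_e$, such that $\gamma_eB$ continues $B$ smoothly across $\del_e$ with the same normal. We require the closed manifold $\hat B$ obtained by these identifications to be connected. By Proposition~\ref{pr:block}, the disjoint union of $B_0$ and a mirror image of $B_0$ is a template.

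Let $P$ be the bundle of oriented orthonormal frames $F:\R^n\to T_xM$, and $G=SO(n)$. Given diffeomorphisms $\sigma_e$ of $P$, we form the closed manifold
\[
Z=(P\times B)/\!\sim,\qquad(F,p)\sim(\sigma_eF,\gamma_e^{-1}p)\quad\mbox{for }p\in\del_e .
\]
It is foliated by leaves made of the \emph{blocks} $\{F\}\times B$. If the $\sigma_e$ preserve a measure $dF$, then Stokes' theorem holds for integration over the blocks followed by integration against $dF$, because the boundary terms cancel.

We write $g_r=r^{-2}g$. In this metric the mean curvature we want is $rH_0$.

\begin{proposition}\label{pr:formal}
For each integer $q$ there is a template $B$ with a rich region, and for small $r>0$ there are a measure $dF$ on $P$, diffeomorphisms $\sigma_e$ preserving it, and a map $\Phi:Z\to M$, such that
\[
\Phi(F,p)=\exp_x\big(rF\,y(F,p,r)\big),\qquad y(F,p,0)=p,
\]
and such that the leaves have mean curvature $rH_0+\calO(r^q)$ in the metric $g_r$. The function $y$, the maps $\sigma_e$ and the density of $dF$ are smooth up to $r=0$, where $dF$ is the Liouville measure. The error estimate may be differentiated.
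\end{proposition}

Only finitely many derivatives are ever used. The word `smooth' may be read as $\calC^j$, with $j$ fixed sufficiently large at the outset in terms of $m$ and $q$.

The proof is an iteration in powers of $r$. To make the linearized problem solvable, we first add finitely many small necks to the template.

\subsection{Additional necks}

Start with the template $B$ made of $B_0$ and its mirror image, with a rich region $U$, and fix an integer $D\geq2$. Let $\calV$ be the space of functions $\psi(F,p)$ on $G\times B$ which are polynomials of degree at most $D$ in the entries of $F$, and which continue smoothly across each $\del_e$ by the rule $\psi(F,p)=\psi(FO_e,\gamma_e^{-1}p)$. These are the sections of a flat Euclidean bundle over $\hat B$, on which $L$ is elliptic and self-adjoint. For $X\in\R^n$, the function $\la X,F\nu\ra$ belongs to $\calV$. We call it a \emph{translation}. Consider the finite dimensional space
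\[
{\mathcal N}=\big\{(\psi,\mathsf S):\ \psi\in\calV,\ \mathsf S\mbox{ symmetric and trace free},\ L\psi=2\la\mathsf S,FAF^{-1}\ra\big\},
\]
and the space $K_0$ of solutions of $L\psi=0$ in $\calV$ which do not depend on $F$.

A \emph{site} is a triple $e=(p,p',O)\in U\times U\times G$ such that $O\nu(p')=-\nu(p)$ and $A(p)+OA(p')O^{-1}$ is invertible on $T_pB$. We put
\[
[\psi]_e(F)=\psi(F,p)+\psi(FO,p').
\]

\begin{lemma}\label{le:sites}
There are finitely many sites, all of whose points are distinct, and numbers $c_e^0\neq0$, such that:

(i) if $(\psi,\mathsf S)\in{\mathcal N}$ and every $[\psi]_e$ vanishes, then $\mathsf S=0$ and $\psi$ is a translation;

(ii) the functionals $[\,\cdot\,]_e$ span the dual of $K_0$, and $\sum c_e^0[\,\cdot\,]_e=0$ on $K_0$.
\end{lemma}

\pf Suppose first that $[\psi]_e=0$ for all sites. By (R2) and continuity, the same is true without the invertibility condition. Hence $\psi(F,p)=\phi(F\nu(p))$ on $G\times U$, for some function $\phi$ on $S^m$. The Gauss map of a minimal hypersurface is harmonic, so the equation for $\psi$ becomes
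\[
\la A^2,\nabla^2\phi+\phi\,I\ra+2\la\mathsf S,A\ra=0.
\]
At each point of $S^m$ this holds for all the matrices in (R1). Thus $\nabla^2\phi+\phi I=0$, and the restriction of $\mathsf S$ to each hyperplane is a multiple of the identity. It follows that $\phi$ is linear and $\mathsf S=0$. By unique continuation, $\psi$ is a translation.

Since ${\mathcal N}$ is finite dimensional, finitely many sites suffice for (i). They also give the first half of (ii), since no nonzero translation is independent of $F$. Take each site twice, with $c_e^0=\pm1$. Translations satisfy $[\psi]_e=0$ at every site, so all these conditions are stable when we move the sites and adjust $c^0_e$ slightly. We can therefore make the points distinct. \epf

For each site, define the motion
\[
\gamma_e(y)=O(y-p')+p-s_e\nu(p),\qquad\mbox{where}\quad f(s_e)=\varpi c_e .
\]
Here $\varpi>0$ is small and $c_e$ is close to $c_e^0$. Given a function $u$ on $\hat B$, apply Lemmas~\ref{le:center} and~\ref{le:neck}, with $d_\pm=d$, to the graph of $u$ near $p$ and the image under $\gamma_e$ of its graph near $p'$. This gives a function $\calF_e$ on $\hat B$, supported near $p$ and $p'$. With $u=\varpi v$, the equation $H(u)+\sum\calF_e=0$ takes the form
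\[
Lv+\sum c_e\,d^{-m}\big(\zeta(x/d)+\calO(d)\big)=o(1)\qquad\mbox{as }\varpi\to0.
\]
Its projection on $K_0$ is $\sum c_e[\,\cdot\,]_e=\calO(d)+o(1)$. By Lemma~\ref{le:sites}(ii), we can solve this for $c=c^0+\calO(d)$. We solve the remaining equation for $v\perp K_0$, with bounds depending on $d$. Schauder's theorem in the variables $(v,c,\theta)$ then gives an exact solution $u_0=\calO(\varpi)$, if first $d$ and then $\varpi$ are small.

Insert the necks in the graph of $u_0$ and cut them along their waists. We obtain a new template $\tilde B$, whose new boundary components are paired by the new motions $\gamma_e$. It has a rich region by Lemma~\ref{le:rich}.

\subsection{The linearized problem}

Take one copy of this configuration for each $F\in G$. At the site $e=(p,p',O)$, the partner of the copy $F$ is the copy $FO$. We deform the family in three ways:

\smallskip

-- the graph function of the copy $F$ becomes $u_0+u(F,\cdot)$, with $u\in\calV$;

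-- its partner at the site $e$ is translated by $a_e(F)\in\R^n$, where $a_e$ is a polynomial of degree at most $D$ with $\int_GF\,a_e(F)\,dF=0$;

-- everything is dilated by $e^{-\lambda}$, with $\lambda\in\R$.

\smallskip

\noindent In each case we eliminate $\theta$ by Lemma~\ref{le:der}. Define the \emph{residual} $\calR=H+\sum\calF_e$, a function on $G\times B$, and the \emph{stress}
\[
T=e^{n\lambda}\int_GF\Big(\int_{\tilde B_F}(I-\nu\otimes\nu)\Big)F^{-1}dF,
\]
where $\tilde B_F$ is the deformed copy with its necks inserted. Before deformation, $\calR=0$ and $T=p_0I$ with $p_0>0$. Dots denote linearizations at the undeformed family.

\begin{lemma}\label{le:onto}
If first $d$ and then $\varpi$ are small, the map
\[
(u,a,\lambda,X)\longmapsto\big(\dot\calR+\la X,F\nu\ra,\ \dot T\big)\in\calV\times\operatorname{Sym}^2(\R^n)
\]
has a right inverse. This inverse can be chosen to commute with the left action of $G$, and then it does not increase degrees which are at least $2$.
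\end{lemma}

\pf Given polynomials $\mathsf b_e(F)$ of degree at most $D$, take
\[
a_e=-\frac{\mathsf b_e(F)}{f'(s_e)}\,\nu(p)+(F^{-1}X_e)^\top,
\]
where $\top$ is the projection on $T_pB$. Since $\int_GF(F^{-1}X_e)^\top dF=\frac mnX_e$, we can choose $X_e$ so that the constraint on $a_e$ holds. Now $f'(s_e)\to0$ as $\varpi\to0$, so Lemma~\ref{le:der} gives
\[
\dot\calR=Lu+\sum\mathsf b_e\,\zeta_*+o(1).
\]
Here $o(1)$ denotes an operator on $(u,\mathsf b,\lambda)$ whose norm tends to zero with $\varpi$.

We turn to $\dot T$, and first omit the necks. The normal varies by $-\nabla u$, so an integration by parts shows that the variation is $-2\iint u\,FAF^{-1}+\lambda p_0I+o(1)$. Apply the first variation formula to linear vector fields vanishing at $p$. It shows that inserting a neck changes $\int(I-\nu\otimes\nu)$ by
\[
\int_{\tilde S}\chi\,\calR\;y\otimes\tilde\nu-\int_S\calR\;y\otimes\nu+\int_S\calF_e\;y\otimes\nu,\qquad|y|\leq Cd.
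\]
As $\calR$ vanishes before deformation, the first two terms together have variation $o(1)$, by Lemma~\ref{le:neck}(iii). The third has variation $\calO(d)|\mathsf b|+o(1)$, because $\varpi|a_e|\leq C|s_e||\mathsf b|$. Hence
\[
\dot T=-2\iint u\,FAF^{-1}+\lambda p_0I+\calO(d)|\mathsf b|+o(1).
\]

The trace of $\dot T$ is controlled by $\lambda$. In the remaining variables, the cokernel of $u\mapsto(Lu,-2\iint uFAF^{-1})$ is ${\mathcal N}$. The parameters $(\mathsf b,X)$ pair with $(\psi,\mathsf S)\in{\mathcal N}$ by
\[
\sum\int_G\mathsf b_e[\psi]_e+\iint\psi\,\la X,F\nu\ra+\calO(d)|\mathsf b|.
\]
By Lemma~\ref{le:sites}(i), they cover the dual of ${\mathcal N}$ when $d$ is small. So the operator without the $o(1)$ terms has a right inverse whose norm is independent of $\varpi$, and those terms can be absorbed. Averaging over $G$ makes the inverse equivariant. The last assertion holds because the polynomials of degree at most $D'$ form a sum of isotypic components of $L^2(G)$. \epf

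\subsection{The iteration}

\noindent{\bf Proof of Proposition~\ref{pr:formal}:}

\step{1} Extend $B$ slightly across its boundary. Our unknowns are a function $\lambda$ on $M$, a function $u$ on $P\times B$, and, for each site, a vector field $Y_e$ on $P$ which preserves the Liouville measure. All three are polynomials in $r$ without constant term.

Identify $P$ with the frame bundle of $g'=e^{2\lambda}g$ by rescaling, and let $dF$ be the Liouville measure of $g'$. For each motion $\gamma_e$, let $\sigma_eF$ be obtained by $g'$-parallel transport of $F$ along the geodesic with initial velocity $rFb_e$ for unit time, followed by composition with $O_e$. At the sites, we precompose this with the time one flow of $e^{-n\lambda}Y_e$. All these maps preserve $dF$.

Map the block $F$ to $M$ by
\[
p\longmapsto\exp_x^{g'}\big(rF(p+(u_0+u)\nu)\big).
\]
In a collar of each $\del_e$, replace this point by its geodesic average with the corresponding point of the adjacent block, using a fixed partition of unity on $\hat B$. At each site, insert the neck of Lemma~\ref{le:der} for the metric $g_r$ and the constant $rH_0$. This defines $\Phi:Z\to M$ for the template $\tilde B$. By Lemma~\ref{le:neck}(i), the leaves have mean curvature $rH_0+\chi\calR$, where now $\calR=H+\sum\calF_e-rH_0$. In the charts $y\mapsto\exp^{g'}_x(rFy)$ everything is smooth up to $r=0$, where it reduces to the Euclidean configuration.

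\step{2} We need a conservation law, which we write in the metric $g$. Define a symmetric tensor field $T$ on $M$ by
\[
\int_M\la T,k\ra=r^{-m}\int_P\int_{\tilde B}\tr_{\rm leaf}k\qquad\mbox{for all symmetric }k.
\]
If we fix $p$ and a local section of $P$, the point $\Phi$ depends on $x$ through a local diffeomorphism close to the identity. So $T$ is smooth in $(x,r)$, and $T=p_0g$ at $r=0$.

Next, let $\Phi_0$ send each block to its base point $x$, except that each collar runs along the geodesic between the two base points concerned. On each leaf $\Phi_0$ has rank at most one. Stokes' theorem for the geodesic homotopy from $\Phi_0$ to $\Phi$ gives
\[
r^{-m}\int_P\int_{\tilde B}\la X,\nu\ra=r\int_M{\mathfrak m}\,\dv X,
\]
where the function ${\mathfrak m}$ is smooth in $(x,r)$ for the same reason as $T$. With $T'=T-rH_0{\mathfrak m}g$, formula (\ref{eq:fv}) becomes
\begin{equation}\label{eq:cons}
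r\int_M\la T',\nabla X\ra=r^{-m}\int_P\int_{\tilde B}\chi\,\calR\,\la X,\nu\ra .
\end{equation}

\step{3} We show by induction on $j\leq q$ that we can achieve
\begin{equation}\label{eq:ind}
\calR=\calO(r^j),\qquad T'=p_0g+\calO(r^j),
\end{equation}
with $u$ and $Y_e$ polynomial on each fibre of $P$, of degree bounded in terms of $j$ alone. For $j=1$ we take all the unknowns to be zero.

Assume (\ref{eq:ind}). In the charts, the data are independent of $F$ at $r=0$. Their Taylor coefficients in $r$ are polynomial on the fibres, since a horizontal derivative raises the degree by one. So the coefficient $\calR_j$ of $r^j$ in $\calR$ is polynomial on the fibres. Its degree has a bound which depends only on $j$, and in particular not on the sites. We choose $D$ at the start to exceed these bounds for all $j\leq q$. Then, on each fibre, $\calR_j$ belongs to $\calV$. Let $T_j$ be the coefficient of $r^j$ in $T'$, and apply the equivariant inverse of Lemma~\ref{le:onto} to $-(\calR_j,T_j)$ at each point of $M$. We obtain smooth global objects $u_j$, $a_e$, $\lambda_j$ and a vector field $X$.

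Let $\xi_e$ be the horizontal field on $P$ which lifts $Fa_e(F)$. Since $\int_GFa_e=0$, its divergence has mean zero on each fibre. We can therefore add a vertical gradient, again polynomial on the fibres, to get a divergence free field $\xi_e'$. Now add $r^ju_j$ to $u$, $r^j\lambda_j$ to $\lambda$, and $r^{j+1}\xi'_e$ to $Y_e$. In the charts, the last of these translates the partner by $r^ja_e$, up to $\calO(r^{j+1})$. At order $r^j$ we have thus made exactly the deformation of \S5.3, and $r{\mathfrak m}$ has changed only by $\calO(r^{j+1})$. Consequently
\[
\calR=-r^j\la X,F\nu\ra+\calO(r^{j+1}),\qquad T'=p_0g+\calO(r^{j+1}).
\]
Test (\ref{eq:cons}) with this same $X$. The left side is $\calO(r^{j+2})$, and the right side is $-c\,r^j\int|X|^2+\calO(r^{j+1})$ with $c>0$. So $X=0$, which completes the induction. \epf

\section{Estimating the spectrum of the linearized operator}

\noindent{\bf Notation:} From here on all quantities refer to the metric $g_r$, and $SM$ has the associated Sasaki metric. We set $R=1/r$ and
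\[
\delta=(10m)^{-2},\qquad\fp=16\dim P/\delta,\qquad\tau=r^b,\qquad\beta=\tau^2,\qquad\epsilon=\tau^3 .
\]
The integer $b$ is large and depends only on $m$. We apply Proposition~\ref{pr:formal} with $q=3b$, call the template $B$ and its rich region $U$, and then let $r\to0$. Constants $C$ may depend on everything except $r$. We write $x\lesssim y$ if $x\leq CR^ky$ with $k$ \emph{depending only on $m$}. The integer $b$ is chosen after these exponents, so that each such $R^k$ is dominated by the fixed positive powers of $1/\tau$ which occur below.

\subsection{A closed approximate solution}

Partition $P$ into $N\sim(\epsilon r)^{-\dim P}$ sets $P_a$ of equal measure and of diameter at most $C\epsilon r$ in a fixed metric (see \cite{GL} for such partitions). Choose $F_a\in P_a$. For each $e$, the measures of the sets $\sigma_eP_a\cap P_{a'}$ form a multiple of a doubly stochastic matrix. By the marriage theorem there is a permutation $a\mapsto e(a)$ such that $\sigma_eP_a$ meets $P_{e(a)}$.

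Glue $\del_e$ in the block $\Phi(F_a,\cdot)$ to $\del'_e$ in the block $\Phi(F_{e(a)},\cdot)$, interpolating in a collar. We obtain a closed oriented immersed hypersurface $\Sigma$, of uniformly bounded geometry, with
\[
H(\Sigma)=rH_0+\calO(\epsilon).
\]
It is homotopic to a map which factors through a graph, so $[\Sigma]=0$.

Let $\Gamma$ denote the Gauss map $p\mapsto(p,\nu(p))\in SM$, both on $\Sigma$ and on $Z$. On $\Sigma$, let $\mu$ be the area measure divided by the constant $\varrho$ which makes its total mass equal to $\operatorname{vol}(SM)\sim R^n$. Then
\begin{equation}\label{eq:rho}
c\,\tau^{-3\dim P}\leq\varrho\leq C\tau^{-4\dim P}.
\end{equation}
On $Z$, let $\mu$ be the product of $dF$ and the area of the leaves, normalized in the same way. All $L^\fp$ and Sobolev norms on $\Sigma$ and $Z$ refer to $\mu$, and $\|\cdot\|$ is the $L^2$ norm.

Send $(F,p)$, for $F\in P_a$, to the point $p$ of the block $a$. Under this map the metrics, shape operators, Gauss maps and measures of $Z$ and $\Sigma$ differ by $\calO(\epsilon)$. We use it to regard functions on $\Sigma$ as functions on $Z$.

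For each $p$, the map $F\mapsto\Gamma(F,p)$ is a submersion with uniform bounds. For a function $u$ on $Z$, let $\Gamma_*u$ be the density of the push-forward of $u\mu$. Then $\Gamma_*1=1+\calO(r)$, and
\[
\bar u:=\Gamma_*u/\Gamma_*1
\]
is the function on $SM$ for which $\bar u\circ\Gamma$ is closest to $u$ in $L^2(Z)$.

\medskip

We now describe the average effect of the necks to be added. Let $\{\varphi_Q\}$ be a standard partition of unity on $SM$ at scale $\beta$. Let $\chi_0(p,p')\in[0,1]$ be a Lipschitz function of $|\det(A(p)+A(p'))|$ which is $0$ below $c_1$ and $1$ above $2c_1$. Define two measures on $\Sigma\times\Sigma$ by
\[
d\pi_\pm=\chi_0(p,p')\sum_Q\frac{\varphi_Q(\Gamma p)\,\varphi_Q(\iota_{\pm\tau}\Gamma p')}{\int\varphi_Q}\,d\mu(p)\,d\mu(p').
\]
Pairs in the support of $\pi_\pm$ satisfy the hypotheses of Lemma~\ref{le:center}, with $s_0=\pm\tau$ and with $C\beta$ in place of $\beta$.

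Let $\mu_\pm$ be the density of the sum of the two marginals of $\pi_\pm$. We compute it by replacing $\Sigma$ with $Z$, at a cost $\calO(\epsilon/\beta)$, and then $\iota_{\pm\tau}$ with $\iota_0$, at a cost $\calO(\tau)$. This gives
\begin{equation}\label{eq:marg}
\mu_\pm\leq C,\qquad|\mu_+-\mu_-|\leq C\tau .
\end{equation}
With $\pi=\pi_++\pi_-$, define the quadratic forms
\[
\calQ(u)=\int\big(u(p)+u(p')\big)^2d\pi,\qquad\calQ^-(u)=\int\big(u(p)-u(p')\big)^2d\pi .
\]
The associated operators, which we denote by the same letters, are bounded on $L^1$ and on $L^\infty$. Let $\Pi$ be the orthogonal projection onto the functions $\la X,\nu\ra$ with $X$ Killing. The operator to be studied is
\[
{\mathbb L}_\kappa:=L+\kappa\,(\calQ+\Pi),\qquad\kappa>0.
\]

\subsection{Estimates for functions of small energy}

Put $\calE(u)=\min(\calQ(u),\calQ^-(u))^{1/2}+\tau\|u\|$.

\begin{lemma}\label{le:mean}
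If $c_1$ is small, then $\|u-\bar u\circ\Gamma\|_{L^2(Z)}\leq C\,\calE(u)$.
\end{lemma}

\pf The shape operators of $\Sigma$ range over a bounded set. By (R2) and compactness, we can fix $c_1$ and $c>0$ with the following property. If $\Gamma p_1$ and $\Gamma p_2$ lie in the support of $\varphi_Q$, then the set of $p'$ with $\chi_0(p_1,p')=\chi_0(p_2,p')=1$ has measure at least $c\int\varphi_Q$ with respect to $\varphi_Q(\iota_\tau\Gamma p')\,d\mu$. Average the inequality
\[
|u(p_1)-u(p_2)|^2\leq2|u(p_1)\pm u(p')|^2+2|u(p_2)\pm u(p')|^2
\]
over such $p'$, and then over $p_1$ and $p_2$. If $u_Q$ is the mean of $u$ with weight $\varphi_Q\circ\Gamma$, we get
\[
\sum_Q\int_\Sigma\varphi_Q(\Gamma p)\,|u-u_Q|^2\leq C\min(\calQ(u),\calQ^-(u)).
\]
So $\phi=\sum u_Q\varphi_Q$ satisfies $\|u-\phi\circ\Gamma\|\leq C\calE(u)$ on $\Sigma$. Passing to $Z$ costs $C(\epsilon/\beta)\|u\|$, and $\bar u$ does at least as well as $\phi$. \epf

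The next lemma is the reason why the number of blocks does not matter. We write $\|\cdot\|_{-j}$ for the norm of the Sobolev space $H^{-j}$.

\begin{lemma}\label{le:comp}
For each $\e>0$ there is $C_\e$ such that, for all $u\in H^1(\Sigma)$,
\[
\|u\|\leq\e\|\nabla u\|+C\,\calE(u)+C_\e\|\bar u\|_{-m-2}.
\]
Moreover, if $\nabla u=0$, then $\inf_{c\in\R}\|u-c\|\lesssim\calE(u)$.
\end{lemma}

\pf Let ${\mathcal D}$ be the contact distribution of $SM$. Let $\nabla_b$ be the derivative along ${\mathcal D}$, and $\Delta_b=\nabla_b^*\nabla_b$. We use the subelliptic estimates \cite{RS}
\[
\|\psi\|_{H^{1/2}}\leq C(\|\nabla_b\psi\|+\|\psi\|),\qquad\|\nabla_b^2\psi\|\leq C(\|\Delta_b\psi\|+\|\psi\|).
\]
They are local, and the local geometry of $SM$ converges as $r\to0$, so the constants are uniform.

Along the leaves, $d\Gamma(v)=(v,Av)\in{\mathcal D}$. By (R2), the planes so obtained from $P\times U$ span ${\mathcal D}$ at each point. Hence, for a fixed cutoff $\mathsf w$ compactly supported in $U$, the endomorphism ${\mathcal G}=\Gamma_*(\mathsf w\,d\Gamma\,d\Gamma^t)$ of ${\mathcal D}$ is uniformly positive. Given a section $V$ of ${\mathcal D}$, consider the leafwise field $W=\mathsf w\,d\Gamma^t({\mathcal G}^{-1}V)$. It satisfies $\Gamma_*(d\Gamma\,W)=V$, and therefore $\Gamma_*(\dv W)=\dv V$. Since the leaves are tangent to ${\mathcal D}$, we also have $\|\dv W\|\leq C(\|V\|+\|\nabla_bV\|)$. Now
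\[
\int\bar u\,\dv V=\int_Z(\bar u\circ\Gamma-u)\dv W-\int_Z\la W,\nabla u\ra,
\]
so Lemma~\ref{le:mean} gives
\begin{equation}\label{eq:weak}
\Big|\int\bar u\,\dv V\Big|\leq C\|\nabla u\|\,\|V\|+C\,\calE(u)\,(\|V\|+\|\nabla_bV\|).
\end{equation}

Take $\psi=(1+\e^2\Delta_b)^{-1}\bar u$ and $V=\e^2\nabla_b\psi$. Then $\bar u-\psi=-\dv V$, $\|V\|\leq\e\|\bar u\|$, $\|\nabla_bV\|\leq C\|\bar u\|$ and $\|\psi\|_{H^{1/2}}\leq C\e^{-1}\|\bar u\|$. Writing $\|\bar u\|^2=\la\bar u,\bar u-\psi\ra+\la\bar u,\psi\ra$, we find
\[
\|\bar u\|\leq C\e\|\nabla u\|+C\,\calE(u)+C\e^{-1}\|\bar u\|_{-1/2}.
\]
Interpolate the last norm between $L^2$ and $H^{-m-2}$, and use Lemma~\ref{le:mean} again. This proves the first assertion.

For the second, take $V=\nabla_b\Delta_b^{-1}(\bar u-c)$ in (\ref{eq:weak}), with $c$ the mean of $\bar u$. By scaling, the first nonzero eigenvalue of $\Delta_b$ is at least a constant times $r^2$. \epf

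We now show that only Killing fields are almost annihilated by both $L$ and $\calQ$.

\begin{lemma}\label{le:obs}
We have $\|u\|\lesssim\|Lu\|+\calQ(u)^{1/2}+\|\Pi u\|$.
\end{lemma}

\pf Let $\calE'=\|Lu\|+\calQ(u)^{1/2}+\tau\|u\|$. The Sobolev norms for $g$ and $g_r$ are equivalent up to powers of $R$, so we may use either.

\step{1} Let $\mathsf w$ be a smooth function supported in $P\times U$, with bounded derivatives. Pair $Lu$ with $\mathsf w\cdot(\psi\circ\Gamma)$, integrate by parts, and replace $u$ by $\bar u\circ\Gamma$ using Lemma~\ref{le:mean}. This gives
\begin{equation}\label{eq:test}
\|\Gamma_*(\mathsf w\,L(\bar u\circ\Gamma))\|_{-2}\lesssim\calE'.
\end{equation}
Let $A_0$ be the trace free part of $A$, and $\nabla^v$ the derivative along the fibres of $SM$. We have $d\Gamma(v)=(v,Av)$ and $H=rH_0+\calO(\epsilon)$. So the chain rule and the Codazzi equation give
\[
-L(\phi\circ\Gamma)=\la A_0^2,\nabla^v\nabla^v\phi+\phi I\ra+\la A_0,{\mathcal D}_1\phi\ra+{\mathcal D}_0\phi+\cdots .
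\]
Here ${\mathcal D}_0$ and ${\mathcal D}_1$ are differential operators on $SM$. The omitted terms have order at most two and coefficients $\calO(\epsilon)$, so they contribute $\lesssim\calE'$ to (\ref{eq:test}).

By (R1), the components of $1$, $A_0$ and $A_0^2$ have a uniformly positive Gram matrix on the fibres of $\Gamma$ in $P\times U$. We can therefore prescribe $\Gamma_*\mathsf w$, $\Gamma_*(\mathsf wA_0)$ and $\Gamma_*(\mathsf wA_0^2)$ at will. Choosing them to be $0$, $0$ and $I$ gives $\|(\Delta^v+m)\bar u\|_{-2}\lesssim\calE'$. Let $\la X,\nu\ra$ be the projection of $\bar u$ on the first spherical harmonics of the fibres, so that $X$ is a vector field on $M$. Then
\[
\|\bar u-\la X,\nu\ra\|_{-2}\lesssim\calE'.
\]

\step{2} It follows that (\ref{eq:test}) holds in $H^{-4}$ with $\la X,\nu\ra$ in place of $\bar u$. Let $k$ be the Lie derivative of the metric along $X$. The formula for the variation of the mean curvature with the metric reads
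\[
L\la X,\nu\ra+\la X,\nabla H\ra=-\la k,A\ra+\tfrac12H\,k(\nu,\nu)-\sum_i(\nabla_{e_i}k)(\nu,e_i)+\tfrac12\sum_i(\nabla_\nu k)(e_i,e_i),
\]
where $e_i$ is an orthonormal basis of $\nu^\perp$. Choose $\Gamma_*\mathsf w=0$ and $\Gamma_*(\mathsf wA_0)$ arbitrary. This bounds the trace free part of $k|_{\nu^\perp}$ in $H^{-4}$. Averaging over $\nu$, we get $k=k_0+2\lambda g_r$ with $k_0$ trace free and $\|k_0\|_{-4}\lesssim\calE'$.

Next choose $\Gamma_*\mathsf w=1$. This gives $\|m\,\del_\nu\lambda-rH_0\lambda\|_{-5}\lesssim\calE'$, and taking the part which is odd in $\nu$ gives $\|d\lambda\|_{-5}\lesssim\calE'$. The function $\lambda$ is a divergence, so it has mean zero. Hence $\|k\|_{-4}\lesssim\calE'$. The Killing operator has injective symbol, so there is a Killing field $X_0$ with $\|X-X_0\|_{-3}\lesssim\calE'$. Thus
\[
\|\bar u-\la X_0,\nu\ra\|_{-3}\lesssim\calE'.
\]

\step{3} Pair this with $\la X_0,\nu\ra\,\Gamma_*1$. Since all norms on Killing fields are equivalent, we obtain $\|X_0\|\lesssim\calE'+\|\Pi u\|$. Hence $\|\bar u\|_{-m-2}\lesssim\calE'+\|\Pi u\|$. Insert this in Lemma~\ref{le:comp}, use $\|\nabla u\|^2\leq\|Lu\|\,\|u\|+C\|u\|^2$, and absorb the term $R^k\tau\|u\|$. \epf

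\subsection{The spectral gap}

\begin{proposition}\label{pr:gap}
There is a constant $\kappa_0\geq1$ such that, for each small $r$, some $\kappa\in[\kappa_0,\kappa_0+1]$ makes ${\mathbb L}_\kappa$ invertible, with
\[
\|u\|_{W^{1,\fp}}\lesssim\|{\mathbb L}_\kappa u\|_{W^{-1,\fp}}.
\]
\end{proposition}

\pf

\step{1} We count the small eigenvalues. If $u$ lies in the span of the eigenfunctions with eigenvalue at most $1$, then $\|\nabla u\|^2+\kappa\calQ(u)\leq C\|u\|^2$. For $\kappa_0$ large, Lemma~\ref{le:comp} gives $\|u\|\leq C\|\bar u\|_{-m-2}$. The inclusion $L^2(SM)\subset H^{-m-2}$ is Hilbert--Schmidt, with squared norm at most $CR^n$. Summing over an orthonormal basis, we see that ${\mathbb L}_{\kappa_0}$ has at most $CR^n$ eigenvalues below $1$.

\step{2} The ordered eigenvalues $\sigma$ are nondecreasing Lipschitz functions of $\kappa$. Almost everywhere, $\del_\kappa\sigma=\calQ(u)+\|\Pi u\|^2$ for some unit eigenfunction $u$. Since $\calQ$ is bounded and nonnegative, $\|Lu\|\leq|\sigma|+C(\del_\kappa\sigma)^{1/2}$. Lemma~\ref{le:obs} therefore gives $1\lesssim|\sigma|+(\del_\kappa\sigma)^{1/2}$.

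So there is $k$, depending only on $m$, such that $\del_\kappa\sigma\geq R^{-k}$ whenever $|\sigma|\leq R^{-k}$. Each eigenvalue thus satisfies $|\sigma|\leq R^{-k-n-1}$ for a set of $\kappa$ of measure at most $2R^{-n-1}$. By Step 1, these sets do not cover $[\kappa_0,\kappa_0+1]$. For $\kappa$ outside them, $\|u\|\lesssim\|{\mathbb L}_\kappa u\|$.

\step{3} Let ${\mathbb L}_\kappa u=\phi$ and $v=|u|^{\fp/2}$. Multiply the equation by $|u|^{\fp-2}u$, and use the elementary inequality
\[
(x+y)(|x|^{\fp-2}x+|y|^{\fp-2}y)\geq c_\fp\,(|x|^{\fp/2}-|y|^{\fp/2})^2.
\]
We obtain
\[
\|\nabla v\|^2+\kappa\,\calQ^-(v)\leq C\|v\|^2+C\|\phi-\kappa\Pi u\|_{L^\fp}\|u\|_{L^\fp}^{\fp-1},
\]
with $C$ independent of $\kappa$. We also have $\|\bar v\|_{-m-2}\leq C\|v\|_{L^1}$. If $\kappa_0$ is large, Lemma~\ref{le:comp} applied to $v$ gives
\[
\|u\|^\fp_{L^\fp}\leq C\|\phi-\kappa\Pi u\|_{L^\fp}\|u\|_{L^\fp}^{\fp-1}+C\|u\|^\fp_{L^{\fp/2}}.
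\]
Interpolating $L^{\fp/2}$ between $L^2$ and $L^\fp$, and using Step 2, we get $\|u\|_{L^\fp}\lesssim\|\phi\|_{L^\fp}$. Local elliptic estimates improve the left side to the $W^{2,\fp}$ norm.

Finally, $\Sigma$ has uniformly bounded geometry. So any $\phi\in W^{-1,\fp}$ can be written as $(1-\Delta)v$ with $\|v\|_{W^{1,\fp}}\leq C\|\phi\|_{W^{-1,\fp}}$. Apply the previous estimate to $u-v$. \epf

We fix this value of $\kappa$.

\section{Existence of constant mean curvature hypersurfaces}

\subsection{The necks which hold $S_0$}

Define $\tau_0$, $\ell_0$, $\lambda_0$ and $d_1$ by
\[
\tau=\tau_0\,(r\tau_0)^{\frac12-\frac1m},\qquad\ell_0^m=\tau_0^{m-1}/r,\qquad\lambda_0^2=\tau_0/r,\qquad d_1=\tau^{1/5},
\]
and fix $\alpha=\min(\delta,1/(2b))$. Then
\begin{equation}\label{eq:sc}
\ell_0/\lambda_0=\tau/\tau_0,\qquad r\ell_0\lambda_0=\tau .
\end{equation}
Up to bounded powers of $R$, we have $\tau_0\approx\tau^{2m/(3m-2)}$ and $\ell_0\approx\tau^{(2m-2)/(3m-2)}$. Comparing exponents, we find for large $b$
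\begin{equation}\label{eq:sc2}
\begin{gathered}
\tau^{2/3}\leq\ell_0\leq\tau^{0.55},\qquad\tau_0^{m-1}d_1^{-m-\alpha}\leq\tau^{1+2\delta},\\
\ell_0^{1-1/m}+(\tau_0/\ell_0)^{2m-2}\leq\tau/\tau_0 .
\end{gathered}
\end{equation}

In the metric $g_r$, the hypersurface $S_0$ has curvature $\calO(r)$. Moreover $H(S_0)-rH_0=r\,\mathsf k$, where $\mathsf k$ is a fixed smooth function. Choose $K>\max|\mathsf k|$. Take a maximal $\ell_0$-separated set $\{p_c\}$ in $S_0$, with Voronoi cells $V_c$. In each cell choose two points $p_c^\pm$, within $\ell_0/4$ of $p_c$ and at least $\ell_0/4$ apart. Define gaps $s_c^\pm$ by
\begin{equation}\label{eq:bal}
f(s_c^\pm)=r\int_{V_c}(\pm K-\mathsf k/2).
\end{equation}
Then $|s_c^\pm|\sim\tau_0$, and there are at most $\tau^{-m}$ of these points.

Fix $p_*\in U$ at which $A$ is invertible. Given any point of $SM$, at least $c\varrho\beta^{2m+1}$ blocks of $\Sigma$ have their point $p_*$ within distance $\beta$ of it. Since $\dim P\geq2m+4$, (\ref{eq:rho}) gives
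\begin{equation}\label{eq:many}
\varrho\,\beta^{2m+1}\geq\tau^{-m-1}.
\end{equation}
We can therefore assign to each $p_c^\pm$ an \emph{anchor}: the point $p_*$ of some block, whose image under $\Gamma$ is within $\beta$ of $\iota_{s_c^\pm}(p_c^\pm,\nu)$. We can also take the anchors on distinct blocks. Each of these pairs satisfies (\ref{eq:nd}).

\subsection{The necks which join $\Sigma$ to itself}

Set
\[
\ell^m=\tau^{m-2},\qquad d=\ell\,\tau^\delta,\qquad\rho=\tau^{1/6}.
\]
Let $\{\varphi_j\}$ be a standard partition of unity on $\Sigma$ at scale $\rho$. In this subsection and the next, integrals with no measure indicated are taken with respect to area. Define
\[
k_p=\sum_j\frac{\varphi_j(p)}{\int\varphi_j}\,\varphi_j,\qquad\calM u(p)=\int k_p\,u .
\]
For a finite set of triples $e=(p,p',s_e)$, with $s_e=\pm\tau$, put $k_e=k_p+k_{p'}$ and
\[
\calQ_Nu=\frac{f'(\tau)}{\kappa}\sum_ek_e\int k_e\,u,\qquad b_N=\sum_ef(s_e)\,k_e .
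\]
Define $\calQ_N^-$ in the same way, using $k_p-k_{p'}$. We call $p$ and $p'$ the \emph{ends} of $e$.

\begin{lemma}\label{le:rand}
There is a finite set of triples, with $(p,p')$ in the support of $\pi_\pm$ when $s_e=\pm\tau$, such that:

(i) the ends are at distance at least $3d$ from each other and $3d_1$ from the anchors, and each ball of radius $\rho$ contains at most $C(\rho/\ell)^m$ ends;

(ii) $|b_N|\leq C\tau^{1+2\delta}$;

(iii) $\calQ_N-\calM\calQ\calM$ and $\calQ_N^--\calM\calQ^-\calM$ have norm at most $C\tau^{2\delta}$ on $L^2$.
\end{lemma}

\pf Draw triples independently, with law proportional to the measure $\kappa\varrho f'(\tau)^{-1}\pi_\pm$ on $\Sigma\times\Sigma\times\{\pm\tau\}$. Let the number of draws be the integer part of its total mass. By (\ref{eq:marg}), the expected density of ends is at most $C\ell^{-m}$, and the expectation of $b_N$ is $\calO(\tau^2)$. Up to a negligible rounding error, the expectation of $\calQ_N$ is $\calM\calQ\calM$.

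We use the matrix Bernstein inequality \cite{Tro}. Let $X_i$ be independent centered symmetric matrices of size $J$, with $\|X_i\|\leq a$ and $\|\sum{\mathbb E}X_i^2\|\leq v$. Then $\|\sum X_i\|\geq x$ with probability at most $2J\exp(-x^2/(2v+2ax/3))$.

Our operators act on the span of the $\varphi_j$, whose dimension is bounded by a power of $1/\tau$. For them $a,v\leq C(\ell/\rho)^m\leq C\tau^{1/2}$. So (iii) holds with probability tending to $1$. The scalar inequality, applied for each $j$, gives (ii) and the bound on the number of ends in the same way.

Call a triple \emph{bad} if one of its ends is within $3d$ of an end of another triple, or within $3d_1$ of an anchor. (The two ends of one triple have opposite normals, so they are far apart on $\Sigma$.) Let $Y$ be the number of bad triples with an end in the support of a given $\varphi_j$. We claim that, for each integer $i$,
\[
{\mathbb E}\,Y^i\leq C_i\,\big(\tau^{3\delta}(\rho/\ell)^m\big)^i .
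\]
To see this, take $i$ such triples together with triples which make them bad. Group these into at most $i$ connected clusters, and integrate along a spanning tree of each cluster. The first triple of a cluster contributes $C(\rho/\ell)^m$, and each further one contributes $C(d/\ell)^m\leq C\tau^{3\delta}$. A cluster with a single triple has an end near an anchor. If that is the end in the support of $\varphi_j$, we gain a factor $C(d_1/\rho)^m\leq C\tau^{3\delta}$. If it is the other end, we gain a factor $C\tau$, by (\ref{eq:many}). Since $\tau^{3\delta}(\rho/\ell)^m\geq1$, the claim follows.

By Markov's inequality with $i$ large, with probability tending to $1$ we have $Y\leq\tau^{2\delta}(\rho/\ell)^m$ for all $j$. Delete the bad triples. This changes $b_N$ by $\calO(\tau^{1+2\delta})$. It changes $\calQ_N$ and $\calQ_N^-$ by $\calO(\tau^{2\delta})$ as operators on $L^\infty$, and hence, by symmetry, on $L^2$. \epf

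The operator $\calQ_N-\calM\calQ\calM$ is bounded on $L^\infty$. By (iii) and the Riesz--Thorin theorem, its norm on $L^\fp$ is $\calO(\tau^{4\delta/\fp})$. By the Poincar\'e inequality, $\calM\calQ\calM-\calQ$ has norm $\calO(\rho)$ from $W^{1,\fp}$ to $W^{-1,\fp}$. So, for $b$ large, the operator
\[
{\mathbb L}_N:=L+\kappa\,(\calQ_N+\Pi)
\]
satisfies the estimate of Proposition~\ref{pr:gap}. The Sobolev inequality on each block gives $\|u\|_{L^\infty}\leq C\varrho^{1/\fp}\|u\|_{W^{1,\fp}}$. By (\ref{eq:rho}) and the choice of $\fp$, we conclude that
\begin{equation}\label{eq:inv}
\|u\|_{L^\infty}\lesssim\tau^{-\delta/4}\,\|{\mathbb L}_Nu\|_{W^{-1,\fp}}.
\end{equation}

\subsection{The fixed point}

Consider the convex set of functions $u$ on $\Sigma\sqcup S_0$ such that
\begin{align}
&|u|\leq\tau^{1+\delta},\qquad\|u\|_{\calC^{2,\alpha}}\leq\tau^{1-(m+2)\delta}&&\mbox{on }\Sigma,\label{eq:b1}\\
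&|u|\leq C_*\tau,\qquad|\nabla u|\leq r^{1/2}\ell_0,\qquad\|u\|_{\calC^{2,\alpha}}\leq r^{1/3}&&\mbox{on }S_0.\label{eq:b2}
\end{align}
The constant $C_*$ will be fixed below. Apply Lemmas~\ref{le:center} and~\ref{le:neck} to the graph of $u$, with $rH_0$ in place of $H_0$ and $\Lambda$ constant. At the triples of Lemma~\ref{le:rand} we take $d_\pm=d$. At the anchors we take the radius to be $\ell_0/20$ on $S_0$ and $d_1$ on $\Sigma$.

In the first case $\varsigma\leq C\tau^{2/3}$ and $\varsigma=o(d)$. In the second, $\eta\leq C(rd_1)^{1/m}\ell_0$, so $\varsigma=o(\ell_0)$. In both cases the gap stays within a factor $1+o(1)$ of its nominal value. The discs which are replaced are therefore disjoint. Let $\calF$ be the sum of the resulting functions. We shall solve
\begin{equation}\label{eq:final}
H(u)+\calF-rH_0=-\kappa\,\Pi u\ \mbox{ on }\Sigma,\qquad H(u)+\calF-rH_0=0\ \mbox{ on }S_0,
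\end{equation}
together with $\vartheta=\theta$ at each neck.

\step{1} On $\Sigma$, define $\tilde u$ by
\[
{\mathbb L}_N\tilde u=-\big(H(u)-rH_0-Lu\big)-\big(\calF-\kappa\calQ_Nu\big).
\]
The first bracket is $\calO(\tau^{3/2})$ in $\calC^{0,\alpha}$. The necks at the anchors contribute $\calO(\tau^{1+2\delta})$ to $\calF$ in $\calC^{0,\alpha}$, by (\ref{eq:sc2}).

For a triple $e$ we have $\e_\pm\leq C\tau^{2\delta}$ and $|u(p)-\calM u(p)|\leq C\rho\,\tau^{1-(m+2)\delta}\leq\tau^{1+2\delta}$. Use Lemmas~\ref{le:neck}(ii) and~\ref{le:center}, and expand $f$ to first order. At each of the two ends of $e$, we find
\[
\int\calF=f(s_e)+f'(\tau)\int k_e\,u+\calO(\tau^{m-1+2\delta}).
\]
Also $|\calF|\leq C\tau^{m-1}d^{-m}=C\tau^{1-m\delta}$. Replace the part of $\calF$ near each end $p$ by the multiple of $k_p$ with the same integral. By the Poincar\'e inequality, this makes a total error $\lesssim\rho\,\tau^{1-m\delta}$ in $W^{-1,\fp}$. Using Lemma~\ref{le:rand}(i) and (ii), we conclude that
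\[
\|\calF-\kappa\calQ_Nu\|_{W^{-1,\fp}}\lesssim\tau^{1+2\delta}.
\]
By (\ref{eq:inv}), $|\tilde u|\leq\tau^{1+\delta}$.

Next, $\|\calF\|_{\calC^{0,\alpha}}\leq C\tau^{1-(m+1)\delta}$. The operators $\calQ_N$ and $\Pi$ map $L^\infty$ to $\calC^{0,\alpha}$ with norm at most $C\rho^{-\alpha}$. Local Schauder estimates now show that $\tilde u$ satisfies (\ref{eq:b1}).

\step{2} On $S_0$, let
\[
\Theta_c=\frac{f'(s_c^+)+f'(s_c^-)}{|V_c|},\qquad\Theta=\max_c\Theta_c .
\]
These numbers are comparable to $\lambda_0^{-2}$. Write $H(u)=rH_0+r\mathsf k-\Delta u+E_0(u)$, so that $|E_0(u)|\leq C(|u|+|\nabla u|^2)$ on the set (\ref{eq:b2}). Define $\tilde u$ by
\begin{equation}\label{eq:S0}
(\Theta-\Delta)\tilde u=\Theta u-\calF-r\mathsf k-E_0(u).
\end{equation}
We claim that
\[
\frac1{|V_c|}\int_{V_c}(\calF+r\mathsf k)=\Theta_c\,\big(u(p_c)+\calO(\tau)\big),
\]
with a constant independent of $C_*$ once $r$ is small. Indeed, the terms of order zero cancel by (\ref{eq:bal}). The displacement of the anchor, the error $\beta+\varsigma^2$ in the gap, the oscillation of $u$ on $V_c$ and the quadratic term $u^2/\tau_0$ are all $o(\tau)$. Finally, the relative error in Lemma~\ref{le:neck}(ii) is $\calO(\tau/\tau_0)$, by (\ref{eq:sc2}).

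The right side of (\ref{eq:S0}) is therefore $f_1+f_2$, where $f_2$ has mean zero on each cell, and
\[
|f_1|\leq\big((1-c)\,C_*+C\big)\,\Theta\tau,\qquad|f_2|\leq Cr .
\]
Let ${\mathcal G}$ be the inverse of $\Theta-\Delta$. By the maximum principle, $|{\mathcal G}f_1|\leq\sup|f_1|/\Theta$. Since $S_0$ is almost flat at scale $\lambda_0$, the derivatives of order $j\leq2$ of the kernel of ${\mathcal G}$ are bounded by $C\,{\rm dist}^{2-m-j}e^{-c\,{\rm dist}/\lambda_0}$. Using the cancellation of $f_2$ on each cell, and (\ref{eq:sc}), we get
\[
|{\mathcal G}f_2|\leq Cr\ell_0\lambda_0=C\tau,\qquad|\nabla{\mathcal G}f_2|\leq Cr\ell_0\log R,\qquad|\nabla{\mathcal G}f_1|\leq CC_*r\ell_0 .
\]
If $C_*$ is large, $\tilde u$ thus satisfies the first two bounds in (\ref{eq:b2}).

The functions $\calF$, $r\mathsf k$, $\Theta u$ and $\Theta\tilde u$ are $\calO(r\tau^{-\alpha})=\calO(r^{1/2})$ in $\calC^{0,\alpha}$, and $E_0(u)$ is $o(r^{1/3})$. Schauder estimates for $\Delta$ give the third bound.

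\step{3} The map $(u,\theta)\mapsto(\tilde u,\vartheta)$ is continuous for the $\calC^2$ topology, and it preserves a compact convex set. By Schauder's theorem it has a fixed point, which solves (\ref{eq:final}).

\subsection{Proof of Theorem~\ref{th:h}}

Let $S$ be the closed immersed hypersurface obtained by inserting all the necks in the graph of $u$, and let $\tilde\nu$ be its normal. Each insertion takes place in a small ball, so $[S]=[\Sigma]+[S_0]=[S_0]$.

Write $\Pi u=\la X,\nu\ra$, with $X$ a Killing field. By Lemma~\ref{le:neck}(i), $H(S)-rH_0$ equals $-\kappa\chi\la X,\nu\ra$ on the part of $S$ which comes from $\Sigma$, and it vanishes on the rest. This is the point at which we use the hypothesis (\ref{eq:flux}). Together with (\ref{eq:fv}), it gives
\[
0=\int_S\big(H(S)-rH_0\big)\la X,\tilde\nu\ra=-\kappa\int\chi\,\la X,\nu\ra\la X,\tilde\nu\ra .
\]
By Lemma~\ref{le:neck}(iii), $\chi=1$ and $\tilde\nu=\nu+o(1)$ outside a set of area $o(|\Sigma|)$. Since $\Gamma_*1=1+\calO(r)$, the last integral is at least $c\,|\Sigma|\sup|X|^2$. Hence $X=0$. So $S$ has constant mean curvature $rH_0$ for $g_r$, that is, $H_0$ for $g$. It is smooth by elliptic regularity.

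Suppose that the necks of \S7.2 did not connect $\Sigma$. Then some union of components of $\Sigma$, with at most half the area, would be joined to the rest by no triple. Its indicator function $v$ satisfies $\calM v=v$ and $\calQ_N^-v=0$. By Lemma~\ref{le:rand}(iii), $\calE(v)\leq C\tau^\delta\|v\|$. This contradicts the second part of Lemma~\ref{le:comp}. Every component of $S_0$ is attached to $\Sigma$, so $S$ is connected. It is oriented, and it is obtained from $S_0$ and a collection of spheres by adding tubes. This proves (i).

For (ii), remove from $S_0$ a disc of radius $(\tau_0\ell_0)^{1/2}$ about the axis of each neck. These discs make up a fraction $\calO((\tau_0/\ell_0)^{m/2})$ of the area. Outside them, (\ref{eq:b2}) and Lemma~\ref{le:neck}(iii) show that $S$ contains a normal graph whose height and slope tend to zero with $r$. Finally, the necks have curvature at least $1/r$ in the metric $g$, which gives (iii). This proves Theorem~\ref{th:h}.

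The maximum of $|A|$ is determined by the image of a closed immersion. Letting $\e\to0$ therefore produces infinitely many distinct images, and this completes the proof of Theorem~\ref{th:main}. \hfill $\Box$

\end{document}
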